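\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\dur}{\mathrm{dur}}
\newcommand{\val}{\mathrm{val}}

\title{An $O(\log\log n)$-Approximation for Deadline TSP in General Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper we consider deadline TSP on arbitrary metrics. The input is a metric on $n$ vertices, a start vertex, and a deadline for each vertex. The task is to find a walk that reaches as many vertices as possible on time. Bansal et al.\ gave an $O(\log n)$-approximation in 2004. The best polynomial-time ratio so far is $O(\sqrt{\log n/\log\log n})$, from recent work of Zhao and Xiao on the more general problem with time windows. The known constant-factor approximation, and the approximation scheme for doubling metrics, have the logarithm of the aspect ratio in the exponent of their running times.

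We give a deterministic polynomial-time $O(\log\log n)$-approximation. It violates no deadline and allows arbitrary rational distances and deadlines. The same ratio holds with prizes and with rewards that decrease over time. Unless NP has subexponential-time algorithms, this separates deadlines from time windows, for which the ratio of Zhao and Xiao is tight.
\end{abstract}

\section{Introduction}

In \emph{deadline TSP} we are given a metric space $(V,d)$ with $|V|=n$, a start vertex $s$, and a deadline $D(v)\ge0$ for each $v\in V$. A vehicle leaves $s$ at time $0$ and moves at unit speed. We want a walk that maximizes the number of distinct vertices $v$ reached by time $D(v)$. We write $\opt$ for this maximum.

The basic special case is \emph{point-to-point (P2P) orienteering}, which asks for a walk between two given vertices that respects a length budget and visits the most vertices. Blum et al.~\cite{Blum} obtained a constant factor for the rooted version by studying the \emph{excess} of a path, which is its length minus the distance between its ends. Bansal et al.~\cite{Bansal} obtained ratio $3$ for the P2P version, and Chekuri, Korula and P\'al~\cite{CKP} obtained $2+\eps$.

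Much less is known when the deadlines differ. Bansal et al.~\cite{Bansal} gave an $O(\log n)$-approximation, which remained the best polynomial-time guarantee for over twenty years. Friggstad and Swamy~\cite{FS} gave an $O(1)$-approximation in time $n^{O(\log n\Delta)}$ for integer distances of at most $\Delta$. Ren and Salavatipour~\cite{RS} gave an approximation scheme for doubling metrics, with a power of $\log\Delta$ in the exponent. Both algorithms guess vertices of the optimum for every scale of excess. When distances are written in binary there can be as many scales as vertices, and the guessing takes exponential time.

Very recently Zhao and Xiao~\cite{ZX} gave a polynomial-time $O(\sqrt{\log n/\log\log n})$-approximation for \emph{orienteering with time windows}, where vertices also have release times. To our knowledge this is the best polynomial-time ratio for deadline TSP as well. They also showed that it is optimal for time windows, even on ultrametrics, unless $\mathrm{NP}\subseteq\mathrm{SUBEXP}$. Further progress on deadline TSP therefore has to use the absence of release times.

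\subsection{Our Results and Techniques}

We improve the ratio exponentially.

\begin{theorem}\label{thm:main}
Deadline TSP has a deterministic $O(\log\log n)$-approximation on every metric with rational distances and deadlines. The running time is polynomial in the bit length of the input, and no deadline is violated.
\end{theorem}

In \emph{monotone-reward TSP}~\cite{FS}, a vertex first visited at time $t$ pays $w_v(t)\ge0$, where $w_v$ is non-increasing and can be evaluated in polynomial time. This includes deadline TSP with prizes.

\begin{corollary}\label{cor:monotone}
Monotone-reward TSP has a deterministic polynomial-time $O(\log\log n)$-approximation, also when an end vertex and a length budget are prescribed.
\end{corollary}

We do not reach a constant ratio, and whether one is possible in polynomial time remains open. The exponent of our running time is a large absolute constant.

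It is easy to break a good walk into P2P orienteering instances (Lemma~\ref{lem:times}). The difficulty is double counting: a dynamic program that chains such instances cannot remember which vertices it has served. Our main contribution is a family of recursive decompositions, called \emph{plans}, with two properties. In \emph{every} plan, each vertex is offered to only $(\log n)^{O(1)}$ of the orienteering instances (Theorem~\ref{thm:overlap}). Yet plans nested to depth $O(\log\log n)$ capture a constant fraction of the optimum (Theorem~\ref{thm:structure}).

The idea is as follows. A walk that passes a vertex $v$ many times contains many loops. Shortcutting a few of them creates a reserve of time. Since there are no release times, the reserve lasts for the rest of the walk, and a later visit to $v$ can use it to serve a whole cluster around $v$. This lets us insist that the cluster doubles in size after polylogarithmically many offers of $v$. It can double only $\log n$ times.

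We optimize over plans by linear programming. Rounding loses the logarithm of the number of offers, and nesting loses the nesting depth. The rounding is arranged so that these two $O(\log\log n)$ losses are added and not multiplied.

Section~\ref{sec:prel} fixes notation. Section~\ref{sec:plans} defines plans and bounds their overlap. Section~\ref{sec:structure} proves the structural theorem, and Section~\ref{sec:alg} gives the algorithm.

\subsection{Related Works}

Bansal et al.~\cite{Bansal} and Farbstein and Levin~\cite{FL} give bicriteria algorithms that may miss deadlines by a factor $1+\eps$. Orienteering has approximation schemes in Euclidean space~\cite{CH} and in doubling metrics~\cite{RS}. For submodular rewards with time windows, recursive greedy~\cite{CP} achieves a logarithmic ratio in quasi-polynomial time, and Belgi and Nutov~\cite{BN} achieve it in polynomial time.

Several of our tools have earlier sources. Splitting a walk recursively at guessed vertices and times is from~\cite{CP}. A dyadic grouping of deadlines underlies~\cite{Bansal}. Shortcutting subpaths of large excess to gain time for later deadlines is central to~\cite{FS,RS}. Zhao and Xiao~\cite{ZX} use a polynomial set of visit times, a shifted grid that gives good cuts a short description, and a search for cuts in stages. Lemmas~\ref{lem:times} and~\ref{lem:tree} and our stages play the same roles, and we prove the versions we need. The telescoping of volumes in Lemma~\ref{lem:tree} is in the style of~\cite{FRT}. Top-down rounding under conditional constraints goes back to Garg, Konjevod and Ravi~\cite{GKR}; see also~\cite{BLR,RZ}. We solve the linear program with an approximate oracle as in Carr and Vempala~\cite{CV}.

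\section{Preliminaries}\label{sec:prel}

Distinct vertices may be at distance zero. After clearing denominators, all distances and deadlines are integers. We assume $n\ge16$, take logarithms to base $2$, and put $h=\lceil\log n\rceil+1$. Walks may wait, since removing the waiting only makes visits earlier.

We use the following result. Prizes reduce to unit prizes in the usual way, by rounding and making copies of vertices.

\begin{theorem}[\cite{Bansal,CKP}]\label{thm:orient}
There are an integer constant $\alpha\ge1$ and a deterministic polynomial-time $\alpha$-approximation for P2P orienteering with nonnegative rational prizes.
\end{theorem}

\paragraph{Events.}
An \emph{event} $a$ consists of a vertex $p(a)$ and a time $t(a)$. We write $a\preceq b$ if the \emph{excess}
\[
\calE(a,b)=t(b)-t(a)-d(p(a),p(b))
\]
is nonnegative. The triangle inequality gives
\begin{equation}\label{eq:super}
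\calE(a,b)\ge\calE(a,z)+\calE(z,b),
\end{equation}
so $\preceq$ is transitive. An \emph{$(a,b)$-walk} starts from $p(a)$ at time $t(a)$ and reaches $p(b)$ by time $t(b)$. Its \emph{spare time} is $t(b)-t(a)$ minus its length.

A vertex $v$ is \emph{safe} for $b$ if $D(v)+d(v,p(b))\ge t(b)$. An $(a,b)$-walk that visits $v$ does so by time $t(b)-d(v,p(b))$. If $v$ is safe for $b$, this visit is on time, and in particular $D(v)\ge t(a)$.

\paragraph{States and blocks.}
Let $S_{\max}$ be the least power of two exceeding $\max D+\max d$, with $S_{\max}\geq 1$, and let $\calS=\{0,1,2,4,\dots,S_{\max}\}$. A \emph{state} is an event $a$ with a label $S(a)\in\calS$, called its \emph{reserve}, whose time has the form
\[
t(a)=t-\Big(1-\frac{j}{2n}\Big)S',\qquad t\in\{0\}\cup\{D(v)+d(v,p(a)):v\in V\},\quad j\in\{0,\dots,n\},\quad S'\in\calS .
\]
The set $\Sigma$ of states has size polynomial in the input length. Put $B=\lceil\log|\Sigma|\rceil$, and note that $B\ge h$.

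Between two states, $a\preceq b$ also requires $S(a)\le S(b)$. A \emph{block} is a pair of states $a\preceq b$, and $[a,b]=\{z\in\Sigma:a\preceq z\preceq b\}$. A block $(a',b')$ is \emph{inside} $(a,b)$ if $a\preceq a'$ and $b'\preceq b$. A block $(a,b)$ is \emph{initial} if $p(a)=s$ and $t(a)=0$.

\paragraph{Clusters.}
The \emph{cluster} $C(v,r)$ is the connected component of $v$ in the graph on $V$ that joins all pairs at distance at most $r$. Any two clusters are nested or disjoint. Doubling a spanning tree gives a closed walk through all of $C(v,r)$ of length at most $2r|C(v,r)|$.

\paragraph{Classes.}
Given a \emph{ground set} $X\subseteq V$, number its vertices by non-increasing deadline. The vertices with $D(v)\ge t$ form a prefix $\{1,\dots,k\}$. Divide this prefix into consecutive ranges whose lengths are the powers of two in the binary expansion of $k$, longest first. These ranges are the \emph{classes at time $t$}.

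There are at most $h$ classes at any time, and each vertex lies in at most $h$ different classes over all times. The times at which a fixed set is a class form an interval. Indeed, $\{i2^\ell+1,\dots,(i+1)2^\ell\}$ is a class exactly when $i$ is even and $(i+1)2^\ell\le k<(i+2)2^\ell$.

\section{Plans with Polylogarithmic Overlap}\label{sec:plans}

\subsection{Split trees and plans}

Trying every state at every level of a recursion takes quasi-polynomial time. We therefore charge each cut for the number of bits needed to name it.

For each block $(a,b)$ and each $0\le i\le B$, compute a set $Z_i(a,b)\subseteq[a,b]$ that meets $[a',b']$ whenever $(a',b')$ is inside $(a,b)$ and $|[a',b']|\ge2^{-i}|[a,b]|$. There are at most $4^B$ sets to meet, and some state always lies in a $2^{-i}$ fraction of those not yet met. So the greedy algorithm gives $|Z_i(a,b)|\le2^{i+1}B$. Put $g=\lceil\log B\rceil$. The \emph{cost} of cutting $(a,b)$ at $z$ is $g+\min\{i:z\in Z_i(a,b)\}$, and is infinite if there is no such $i$.

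\begin{definition}[split tree]
A \emph{split tree} for a block $(a,b)$ is an ordered binary tree of height at most $h$ of one of two forms:
\begin{itemize}
\item a single leaf, which carries a block inside $(a,b)$;
\item an internal node, which carries $(a,b)$ and a cut $z\in[a,b]$ of finite cost, and whose left and right subtrees are split trees for $(a,z)$ and $(z,b)$.
\end{itemize}
\end{definition}

We write $(a_\sigma,b_\sigma)$ for the block carried by a node $\sigma$, and put $\calE(\sigma)=\calE(a_\sigma,b_\sigma)$ and $\dur(\sigma)=t(b_\sigma)-t(a_\sigma)$.

Draw a node $\tau$ as an interval, its children as the two halves of that interval, and so on. A descendant $\sigma$ is \emph{early in $\tau$} if the distance between the right ends of their intervals is at least $60h$ times the length of the interval of $\sigma$. This depends only on the left and right turns on the path from $\tau$ to $\sigma$.

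A split tree is \emph{regular} if every internal node $\sigma$ satisfies:
\begin{enumerate}
\item[(R1)] $\calE(\sigma)\ge S(a_\sigma)/2$;
\item[(R2)] $\calE(\sigma)\le3S(b_\tau)$ for every ancestor $\tau$ in which $\sigma$ is early.
\end{enumerate}
Informally, blocks of small excess are not cut, and old excess has been turned into reserve. A split tree is \emph{cheap} if, for every internal node, the cuts of its proper ancestors have total cost less than $B$.

Let $\calY$ consist of $0$ and the powers of $1+1/h$ in $[1,3hn]$. Thus $|\calY|=O(h^2)$.

\begin{definition}[plan]
A \emph{plan} is a cheap regular split tree in which every non-root node $\sigma$ has a \emph{size} $Y_\sigma\in\calY$. The size of a non-root internal node must be at least the sum of the sizes of its children.
\end{definition}

\begin{definition}[admissible vertex]
Fix a plan, a ground set $X$ and a leaf $\lambda$, and put $r_\lambda=S(a_\lambda)/(4n^2)$. A vertex $v\in X$ is \emph{admissible} at $\lambda$ if it is safe for $b_\lambda$, some $(a_\lambda,b_\lambda)$-walk visits it, and either $D(v)<t(b_\lambda)$ or the class $J$ of $v$ at time $t(b_\lambda)$ satisfies both of the following:
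\begin{enumerate}
\item[\rm(A1)] $|C(v,r_\lambda)\cap J|\le Y_\lambda$;
\item[\rm(A2)] $|C(v,\dur(\sigma))\cap J|\ge Y_\sigma/(8h^3)$ for every non-root internal ancestor $\sigma$ of $\lambda$ such that $J$ is a class at time $t(b_\sigma)$.
\end{enumerate}
\end{definition}

The \emph{history} of a node lists, for each proper ancestor, its cut, the sizes of its two children, and the child that was followed. An \emph{option} at a node is either to become a leaf with a specified block, or to make a specified cut with specified sizes for the children. Every condition above concerns only one node, its history and its option. So the plans for a block are exactly the trees obtained by choosing, from the top down, any permitted option at each node. A leaf option is always permitted.

\begin{lemma}\label{lem:count}
The plans for a fixed block have $2^{O(B)}$ possible histories in total. The histories and their options can be listed in polynomial time.
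\end{lemma}
\begin{proof}
A cut costs at most $B+g\le2B$, so the cuts in a history cost at most $3B$ in total. Hence a history has at most $3B/g$ steps, and there are $B^{O(B/g)}=2^{O(B)}$ sequences of costs. A step of cost $g+i$ can be chosen in at most $2^{i+1}B\cdot2|\calY|^2=2^{O(g+i)}$ ways. Each sequence of costs therefore gives $2^{O(B)}$ histories. A history has at most $|\Sigma|^2+|\Sigma||\calY|^2$ options.
\end{proof}

\subsection{Bounding the overlap}

\begin{theorem}\label{thm:overlap}
There is a bound $M=O(h^{10})$ such that, for every plan and every ground set, each vertex is admissible at no more than $M$ leaves.
\end{theorem}
\begin{proof}
Fix $v$. If $v$ is admissible at $\lambda$ and $D(v)<t(b_\lambda)$, then $D(v)\in[t(a_\lambda),t(b_\lambda))$. This holds for at most one leaf.

Every other leaf $\lambda$ where $v$ is admissible has a \emph{type} $(J,\mu)$. Here $J$ is the class of $v$ at time $t(b_\lambda)$, and $\mu$ is the power of two with $\mu\le|C(v,r_\lambda)\cap J|<2\mu$. There are at most $h^2$ types. Fix one and call its leaves \emph{marked}. Let $\rho$ be the least radius with $|C(v,\rho)\cap J|\ge2\mu$, or $\infty$ if there is none. Every marked leaf satisfies
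\begin{equation}\label{eq:marked}
Y_\lambda\ge\mu\qquad\text{and}\qquad S(a_\lambda)<4n^2\rho .
\end{equation}

Put $m=32h^4+2$ and $F=240h^3m+2$. We claim that if $\lambda$ and $\lambda'$ are the first and last of $F$ consecutive marked leaves, then
\begin{equation}\label{eq:double}
S(a_{\lambda'})\ge\max\{2S(a_\lambda),\ \rho/3\}.
\end{equation}
Reserves do not decrease from left to right. So $2h+3$ disjoint groups of $F$ marked leaves would end with a reserve of at least $2^{2h+2}\rho/3\ge4n^2\rho$, contrary to \eqref{eq:marked}. The claim thus gives $O(h^8)$ leaves of each type, which proves the theorem.

To prove \eqref{eq:double}, note that the leaves strictly between two given leaves are the leaves of at most $2h$ subtrees. Hence some node $\tau$ strictly between $\lambda$ and $\lambda'$ has at least $120h^2m$ marked leaves below it. At each depth, at most $60h$ nodes of its subtree are not early in $\tau$, so there are at most $60h^2$ such nodes in all. The leaves below $\tau$ are therefore covered by at most $120h^2$ subtrees, each of which is a single leaf or has an early root. Consequently there is an internal node $\sigma$, early in $\tau$, with at least $m$ marked leaves. By (R2),
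\[
\calE(\sigma)\le3S(b_\tau)\le3S(a_{\lambda'}).
\]
It remains to show that $\calE(\sigma)\ge6S(a_\lambda)$ and $\calE(\sigma)\ge\rho$.

The subtree of $\sigma$ has at least $m-1$ internal nodes on at most $h$ levels, so one level has at least $12$ of them. By (R1) each has excess at least $S(a_\lambda)/2$. Now \eqref{eq:super} gives $\calE(\sigma)\ge6S(a_\lambda)$.

Next let $\lambda_1,\lambda_2$ be the first and last marked leaves below $\sigma$. Some node $\sigma'$ strictly between them has at least $(m-2)/(2h)=16h^3$ marked leaves, so $Y_{\sigma'}\ge16h^3\mu$ by \eqref{eq:marked}. The set $J$ is a class at times $t(b_{\lambda_1})$ and $t(b_{\lambda_2})$, and hence at the intermediate time $t(b_{\sigma'})$. Applying (A2) to a marked leaf below $\sigma'$ gives $|C(v,\dur(\sigma'))\cap J|\ge2\mu$. Thus $\dur(\sigma')\ge\rho$.

Finally, $v$ can be visited within each of $\lambda_1$ and $\lambda_2$. So there are times $t_1,t_2$ with
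\[
a_\sigma\preceq(v,t_1)\preceq a_{\sigma'}\preceq b_{\sigma'}\preceq(v,t_2)\preceq b_\sigma .
\]
By \eqref{eq:super}, $\calE(\sigma)\ge t_2-t_1\ge\dur(\sigma')\ge\rho$.
\end{proof}

\section{Structural Theorem}\label{sec:structure}

A \emph{filled plan} is a plan together with, for each leaf $\lambda$, an $(a_\lambda,b_\lambda)$-walk and a set $A_\lambda$ of vertices on that walk that are admissible at $\lambda$. It is \emph{disjoint} if the sets $A_\lambda$ are pairwise disjoint.

We nest plans in $Q$ \emph{stages}. The ground set for a block $(a,b)$ in stage $q$ is
\[
X_1(a,b)=V,\qquad X_q(a,b)=\{v:t(a)\le D(v)<t(b)\}\quad(q\ge2).
\]
Put $\Phi_{Q+1}=0$, and for $1\le q\le Q$ let
\[
\Phi_q(a,b)=\max\sum_{\lambda}\big(|A_\lambda|+\Phi_{q+1}(a_\lambda,b_\lambda)\big).
\]
The maximum is over disjoint filled plans for $(a,b)$ with ground set $X_q(a,b)$. The leaves of a plan have disjoint ground sets in the next stage. So a vertex contributes at most once per stage, and $\Phi_q\le Qn$.

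\begin{theorem}[structure theorem]\label{thm:structure}
There is a choice of $Q=O(\log h)$, depending only on $n$, for which some initial block $(a,b)$ has $\Phi_1(a,b)\ge\opt/16$.
\end{theorem}

\noindent{\bf Overview of the proof:}
We transform an optimum walk in four steps. First we restrict its checkpoints to polynomially many times. Then we shortcut parts of it to create the reserves. Next we build a regular split tree whose cuts have small total cost. Finally we divide this tree into cheap pieces, and move visits between the leaves of each piece to make them admissible.

\subsection{Checkpoints and reserves}

\begin{lemma}\label{lem:times}
There are events $(s,0)=e_0\preceq e_1\preceq\dots\preceq e_k$ and disjoint nonempty sets $P_1,\dots,P_k$ of total size at least $\opt/2$ with the following properties for $j\ge1$. The time $t(e_j)$ equals $D(v)+d(v,p(e_j))$ for some $v$. Some $(e_{j-1},e_j)$-walk visits $P_j$, and all of $P_j$ is safe for $e_j$.
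\end{lemma}
\begin{proof}
List the vertices served by an optimum walk in order of first visit, and divide the list into runs from right to left. A run begins with the last remaining vertex and extends leftwards as long as its vertices are safe for the event of that last visit. Number the runs from left to right, and let $f_i$ be the last event of run $i$. Put
\[
z_i=\Big(p(f_i),\ \min_{v\text{ in run }i}\big(D(v)+d(v,p(f_i))\big)\Big),\qquad f_0=z_0=z_{-1}=(s,0).
\]
Then $f_i\preceq z_i$, run $i$ is safe for $z_i$, and $t(z_i)\le D(p(f_i))$. If run $i$ is not the last, then $p(f_i)$ is not safe for $f_{i+1}$, and so $z_i\preceq f_{i+1}$. Therefore $z_{i-2}\preceq f_{i-1}\preceq f_i\preceq z_i$ for all $i\ge1$, and some $(z_{i-2},z_i)$-walk visits run $i$. Keep the odd runs or the even runs, whichever contain more vertices.
\end{proof}

In the next lemma, \emph{leg} $j$ consists of a block $(c_{j-1},c_j)$, a possibly empty vertex set $O_j$, and a real number $\eta_j$ called its \emph{center}.

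\begin{lemma}\label{lem:reserve}
There are an integer $W\in[\opt/2,n]$, states $c_0\preceq\dots\preceq c_m$ with $p(c_0)=s$ and $t(c_0)=0$, disjoint sets $O_1,\dots,O_m$, and centers $0<\eta_1<\dots<\eta_m<W$ with the following properties. For real $\xi$, write $c(\xi)=c_j$, where $j$ is the number of centers that are at most $\xi$.
\begin{enumerate}
\item[\rm(a)] We have $3W/4\le\sum_j|O_j|\le W$, and centers are at least $1$ apart. If an interval $I$ contains two or more centers, then $\sum_{\eta_j\in I}|O_j|\le2|I|$.
\item[\rm(b)] Suppose $O_j\ne\emptyset$ and let $S=S(c_{j-1})$. Some $(c_{j-1},c_j)$-walk visits $O_j$ with spare time at least $S/(2n)$. Every $v\in O_j$ has $D(v)+d(v,p(c_j))\ge t(c_j)+S/2$.
\item[\rm(c)] If $(\xi_1,\xi_2]$ contains two or more centers and $\xi_3\ge\xi_2+20h(\xi_2-\xi_1)$, then $\calE(c(\xi_1),c(\xi_2))\le3S(c(\xi_3))$.
\end{enumerate}
\end{lemma}
\begin{proof}
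Start from Lemma~\ref{lem:times}. Put $x_j=|P_1|+\dots+|P_j|$, $W=x_k$ and $K=4h$. For all integers $0\le\ell<h$ and $1\le q\le W/(K2^\ell)$, consider the pairs $i<j$ with
\[
(q-1)K2^\ell\le x_i<qK2^\ell\qquad\text{and}\qquad x_j-x_i\le2^\ell .
\]
If there are any, \emph{select} one that maximizes $\calE(e_i,e_j)$, and discard $P_{i+1},\dots,P_j$. At most $hW/K=W/4$ vertices are discarded in total.

Let $R_l$ be the largest excess of a selected pair $(i,j)$ with $j\le l$, or $0$ if there is none. Let $S_l$ be the largest element of $\calS$ that is at most $R_l$. Since $R_l$ is an integer below $S_{\max}$, we have $R_l\le2S_l$. We claim that
\begin{equation}\label{eq:old}
\calE(e_i,e_j)\le2S_l\qquad\text{whenever $i<j$ and }x_l\ge x_i+2(K+1)(x_j-x_i).
\end{equation}
To see this, take the least $\ell$ with $2^\ell\ge x_j-x_i$. Then $x_i+(K+1)2^\ell\le x_l\le W$, so $(i,j)$ was considered for this $\ell$ and some $q$. The pair $(i',j')$ selected there has $x_{j'}<x_i+(K+1)2^\ell\le x_l$. Thus $\calE(e_i,e_j)\le R_l$.

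\emph{Keep} an index unless it lies strictly between the two indices of a selected pair. Each kept index $j$ gives a state with vertex $p(e_j)$ and time
\[
t'_j=t(e_j)-\Big(1-\frac j{2n}\Big)S_j .
\]
Its reserve is $S_{j^+}$, where $j^+$ is the next kept index. The last state has reserve $S_{\max}$.

We check that these states form a chain. Let $i<j$ be consecutive kept indices. If $S_i=S_j$, then
\begin{equation}\label{eq:spare}
t'_j-t'_i\ge t(e_j)-t(e_i)+S_j/(2n).
\end{equation}
If $S_i<S_j$, a selected pair of excess at least $S_j$ ends in $(i,j]$. It starts at or after $i$, because $i$ is kept. Hence $\calE(e_i,e_j)\ge S_j$, and $t'_j-t'_i\ge t(e_j)-S_j-t(e_i)\ge d(p(e_i),p(e_j))$.

Give the leg from $i$ to $j$ the center $(x_i+x_j)/2$. Its set is $P_j$ if $P_j$ was not discarded, and is empty otherwise. If $P_j$ was not discarded, then $j-1$ and $j$ are both kept and $S_{j-1}=S_j$. So (b) follows from \eqref{eq:spare} and $t'_j\le t(e_j)-S_j/2$.

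The intervals $[x_i,x_j]$ of the legs tile $[0,W]$ and have length at least $1$. Two or more consecutive intervals have total length at most twice the distance between their extreme centers. This gives (a).

For (c), let $i,j$ be the kept indices of $c(\xi_1),c(\xi_2)$. Then $x_i\le\xi_2$ and $x_j-x_i\le2(\xi_2-\xi_1)$. If $c(\xi_3)$ is the last state, (c) holds because all times in the chain lie in $[0,S_{\max}]$. Otherwise $S(c(\xi_3))=S_l$ for an index $l$ with $x_l>\xi_3\ge x_i+2(K+1)(x_j-x_i)$. By \eqref{eq:old}, $\calE(c(\xi_1),c(\xi_2))\le\calE(e_i,e_j)+S_i\le3S_l$.
\end{proof}

\subsection{Building a regular split tree}

\begin{lemma}\label{lem:tree}
There are an absolute constant $\kappa$, a regular split tree $\calT$ for an initial block, and disjoint sets $O_\lambda$ for its leaves, of total size at least $\opt/8$, such that:
\begin{enumerate}
\item[\rm(i)] all of $O_\lambda$ is safe for $b_\lambda$;
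\item[\rm(ii)] if the union of the sets at or below a node $\sigma$ is nonempty, some $(a_\sigma,b_\sigma)$-walk visits it with spare time at least $S(a_\sigma)/(2n)$;
\item[\rm(iii)] if $O_\lambda\neq\emptyset$, the cuts above $\lambda$ cost at most $\kappa B\log h$ in total.
\end{enumerate}
\end{lemma}
\begin{proof}
We use the legs of Lemma~\ref{lem:reserve}.

\smallskip\noindent{\bf The grid.}
Let $\ell^*=\lceil\log W\rceil\le h-1$ and choose $\omega$ uniformly from $[0,2^{\ell^*})$. For $0\le\ell\le\ell^*$ put $G_\ell=-\omega+2^\ell\mathbb Z$. The \emph{cells} are the half-open intervals obtained by repeatedly halving the root cell $(-\omega,-\omega+2^{\ell^*+1}]$, down to length $1$. The root cell contains all centers and lies in $[-2W,4W]$.

Let $\delta=2^{-\lceil\log(16h)\rceil}$. Leg $j$ \emph{survives} if $O_j\ne\emptyset$ and $\eta_j$ is at distance more than $\delta2^\ell$ from $G_\ell$ for every $\ell$. A nonempty leg fails to survive with probability at most $2\delta h\le1/8$.

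For $\xi\in G_0$ let $\rho(\xi)=\delta2^\ell/4$, where $\ell\le\ell^*$ is largest with $\xi\in G_\ell$. Then
\begin{equation}\label{eq:far}
|\eta_j-\xi|>4\rho(\xi)\qquad\text{for every surviving leg $j$ and every }\xi\in G_0 .
\end{equation}
For real $\xi$ and $r>0$ put $\calD(\xi,r)=[c(\xi-r),c(\xi+r)]$ and $f(\xi,r)=\log|\calD(\xi,r)|$. The function $f$ takes values in $[0,B]$, is non-decreasing in $r$, and does not depend on $\omega$.

\smallskip\noindent{\bf The tree.}
The nodes of $\calT$ are cells. Each end $\xi$ of a node receives a state $z(\xi)\in\calD(\xi,\rho(\xi))$. For the two ends of the root we take $z(\xi)=c(\xi)$.

Consider a node $I=(\xi,\xi']$, and let $(a,b)=(z(\xi),z(\xi'))$. By \eqref{eq:far}, every surviving leg with center in $I$ is inside $(a,b)$. We make $I$ internal if it contains at least two surviving centers and some vertex of those legs is not safe for $b$. Otherwise $I$ is a leaf. A leaf with exactly one surviving leg carries the block of that leg, and every other leaf carries $(a,b)$. Cells of length $1$ contain at most one center, so the height is at most $h$.

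Suppose $I$ is internal, with length $2^{\ell+1}$ and midpoint $\zeta$. Then $\rho(\zeta)=\delta|I|/8$, and \eqref{eq:far} gives $\rho(\xi),\rho(\xi')<|I|/4$. Hence
\[
\calD(\zeta,\delta|I|/8)\subseteq[a,b]\subseteq\calD(\zeta,|I|).
\]
By the definition of the sets $Z_i(a,b)$, we can choose the cut $z(\zeta)\in\calD(\zeta,\rho(\zeta))$ with cost at most $g+1+F_\ell(\zeta)$, where
\[
F_\ell(\zeta)=f(\zeta,2^{\ell+1})-f(\zeta,\delta2^{\ell-2})\ge0 .
\]
For now, let $O_\lambda$ be the union of the sets of the surviving legs in the leaf $\lambda$. Property (i) holds by construction and Lemma~\ref{lem:reserve}(b). Property (ii) follows by joining the walks of Lemma~\ref{lem:reserve}(b) with direct moves.

\smallskip\noindent{\bf Regularity.}
Let $I=(\xi,\xi']$ be internal with block $(a,b)$. Some vertex $v$ of a surviving leg $j$ in $I$ is not safe for $b$. The walk of that leg visits $v$ at a time $t\le t(c_j)-d(v,p(c_j))\le D(v)-S(c_{j-1})/2$. Therefore
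\[
\calE(a,b)\ge t(b)-t-d(v,p(b))>D(v)-t\ge S(a)/2,
\]
which is (R1).

Now let $I$ be early in an ancestor with right end $\xi''$, so that $\xi''-\xi'\ge60h|I|$. Put
\[
\xi_1=\xi-|I|/4,\qquad\xi_2=\xi'+|I|/4,\qquad\xi_3=\xi''-\rho(\xi'').
\]
By \eqref{eq:far}, $\rho(\xi'')<(\xi''-\xi)/4$. Thus
\[
\xi_3-\xi_2\ge\tfrac34(\xi''-\xi')-\tfrac12|I|\ge30h|I|=20h(\xi_2-\xi_1).
\]
Lemma~\ref{lem:reserve}(c) gives $\calE(a,b)\le\calE(c(\xi_1),c(\xi_2))\le3S(c(\xi_3))\le3S(z(\xi''))$, which is (R2).

\smallskip\noindent{\bf Cost.}
Let $\Gamma$ be the sum, over all leaves $\lambda$, of $|O_\lambda|$ times the cost of the cuts above $\lambda$. By Lemma~\ref{lem:reserve}(a), an internal cell of length $2^{\ell+1}$ has at most $2^{\ell+2}$ vertices below it. Its midpoint lies in $G_\ell\cap[-2W,4W]$, and $G_\ell$ is a uniformly shifted grid of spacing $2^\ell$. Hence
\[
\E[\Gamma]\le Wh(g+1)+4\int_{-2W}^{4W}\sum_{\ell=0}^{\ell^*}F_\ell(\zeta)\,d\zeta .
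\]
For each fixed $\zeta$ the sum telescopes to at most $B\log(8/\delta)=O(B\log h)$. Also $h\log B\le B\log h$, because $B\ge h\ge5$. So $\E[\Gamma]\le(\kappa/8)WB\log h$ for an absolute constant $\kappa$.

By Markov's inequality, applied twice, there is an $\omega$ for which $\Gamma\le(\kappa/4)WB\log h$ and the non-surviving legs contain at most $W/4$ vertices. Fix it. Empty the set of every leaf that violates (iii), which removes at most $W/4$ further vertices. At least $3W/4-W/4-W/4\ge\opt/8$ vertices remain.
\end{proof}

\subsection{Making the visits admissible}

\begin{lemma}\label{lem:patch}
Consider a cheap regular split tree, a ground set $X$, and disjoint sets $U_\lambda\subseteq X$ for its leaves. Suppose that each nonempty $U_\lambda$ is safe for $b_\lambda$ and is visited by an $(a_\lambda,b_\lambda)$-walk with spare time at least $S(a_\lambda)/(2n)$. Then the tree extends to a disjoint filled plan with $\sum_\lambda|A_\lambda|\ge\frac12\sum_\lambda|U_\lambda|$.
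\end{lemma}
\begin{proof}
Call $u\in U_\lambda$ \emph{local} if $D(u)<t(b_\lambda)$. Otherwise let $J$ be the class of $u$ at time $t(b_\lambda)$, and call $C(u,r_\lambda)\cap J$ a \emph{$J$-patch} with \emph{witness} $(u,\lambda)$. For fixed $J$, any two $J$-patches are nested or disjoint. Keep the inclusion-maximal $J$-patches, each with one witness. They are disjoint and cover all $J$-patches.

Let $U$ consist of the local vertices and the vertices of all kept patches. Then $U$ contains every $U_\lambda$. For a node $\sigma$, let $y_\sigma$ be the total size of the kept patches whose witness leaf is at or below $\sigma$. A vertex lies in at most $h$ classes, so the kept patches have total size at most $h|U|$.

Define sizes from the bottom up. At a leaf, round $y_\lambda$ up to an element of $\calY$. At a non-root internal node, round up the sum of the sizes of its children. Then $Y_\sigma\le(1+1/h)^hy_\sigma\le3y_\sigma\le3hn$, so the sizes are well defined and we have a plan.

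At each leaf $\lambda$, extend the given walk by a closed walk through every distinct cluster $C(u,r_\lambda)$ for which $(u,\lambda)$ is a kept witness. These clusters are disjoint, so the added length is at most $2nr_\lambda=S(a_\lambda)/(2n)$. The result is still an $(a_\lambda,b_\lambda)$-walk. If $U_\lambda=\emptyset$, use the direct walk.

Place each $v\in U$ at exactly one leaf. A local vertex stays at its own leaf, where it is admissible. For any other $v$, choose a kept $J$-patch containing it, with witness $(u,\lambda)$, and place $v$ at $\lambda$. Then $v$ is on the walk of $\lambda$, and $J$ is its class at time $t(b_\lambda)$. In particular $v$ is safe for $b_\lambda$. Since $C(v,r_\lambda)=C(u,r_\lambda)$, condition (A1) holds.

It remains to count the violations of (A2). Fix a non-root internal node $\sigma$ and a class $J$ at time $t(b_\sigma)$. Let $U'$ be the set of vertices placed below $\sigma$ with class $J$. A single $(a_\sigma,b_\sigma)$-walk visits all of them, so $U'\subseteq C(v,\dur(\sigma))\cap J$ for every $v\in U'$. If any of them violates (A2) at $\sigma$, then $|U'|<Y_\sigma/(8h^3)$.

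There are at most $h$ classes for each $\sigma$ and at most $h$ levels. The sizes on one level sum to at most $3h|U|$. So at most $h\cdot h\cdot3h|U|/(8h^3)\le|U|/2$ vertices violate (A2). Let $A_\lambda$ consist of the other vertices placed at $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Divide the tree $\calT$ of Lemma~\ref{lem:tree} into \emph{pieces}. A piece grows downward from its root. It stops at a node if that node is a leaf of $\calT$, or if the cuts above the node within the piece cost at least $B$. The piece of stage $1$ starts at the root of $\calT$. Each leaf of a stage-$q$ piece that is internal in $\calT$ starts a piece of stage $q+1$. Every piece is a cheap regular split tree. By (iii), the path to a leaf with a nonempty set meets at most $Q=\lceil\kappa\log h\rceil+1$ pieces.

For each vertex $v$ in the sets of Lemma~\ref{lem:tree}, follow the path to its leaf in $\calT$. Assign $v$ to the first piece whose leaf $\lambda$ on this path has $v$ safe for $b_\lambda$, and put $v$ in $U_\lambda$. Such a piece exists by (i). Suppose it has stage $q\ge2$ and root block $(a,b)$. Then $v$ is not safe for $b$, so $D(v)<t(b)$. Also $D(v)\ge t(a_\lambda)\ge t(a)$. Hence $v\in X_q(a,b)$.

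By (ii), Lemma~\ref{lem:patch} applies to each piece with the ground set of its stage. Induction from stage $Q$ back to stage $1$ shows that $\Phi_1$ of the initial block is at least half the number of assigned vertices. This is at least $\opt/16$.
\end{proof}

\section{An $O(\log\log n)$-Approximation for Deadline TSP}\label{sec:alg}

\subsection{Finding a fractional solution}

We relax disjointness to a condition on a distribution over filled plans. For a filled plan $P$ and a history $H$, let $\chi_H(P)$ be $1$ if $P$ has a node with history $H$, and $0$ otherwise. Let $N_{H,v}(P)$ be the number of leaves $\lambda$ at or below that node with $v\in A_\lambda$, or $0$ if there is no such node. If $P$ is disjoint, then $N_{H,v}(P)\le\chi_H(P)$.

\begin{lemma}\label{lem:lp}
Put $\Psi_{Q+1}=0$. For all $1\le q\le Q$ and all blocks $(a,b)$, we can compute in deterministic polynomial time an integer $\Psi_q(a,b)\ge\Phi_q(a,b)$ and an explicit distribution $\pi$ over filled plans for $(a,b)$ with ground set $X_q(a,b)$, such that
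\begin{align}
\E_\pi\Big[\sum_\lambda\big(\alpha|A_\lambda|+\Psi_{q+1}(a_\lambda,b_\lambda)\big)\Big]&\ge\Psi_q(a,b),\label{eq:lp1}\\
\E_\pi[N_{H,v}]&\le\E_\pi[\chi_H]\qquad\text{for all }H,v.\label{eq:lp2}
\end{align}
\end{lemma}
\begin{proof}
We treat $q=Q,\dots,1$ in turn. Let $\val(P)$ be the sum inside the expectation in \eqref{eq:lp1}. For each target $\theta\in\{0,\dots,Qn\}$, consider the following system in variables $\nu\ge0$ and $\beta_{H,v}\ge0$, with one inequality for each filled plan $P$:
\begin{equation}\label{eq:dual}
\nu\,(\val(P)-\theta)+\sum_{H,v}\beta_{H,v}\big(\chi_H(P)-N_{H,v}(P)\big)\le-1 .
\end{equation}
By Lemma~\ref{lem:count} there are polynomially many variables. The coefficients are polynomially bounded integers.

Given $(\nu,\beta)\ge0$, we look for a violated inequality as follows. For each history $H$ and each leaf option at $H$, give every admissible vertex $v$ the prize
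\[
\max\Big\{0,\ \alpha\nu-\sum_{H'}\beta_{H',v}\Big\},
\]
where $H'$ ranges over the prefixes of $H$, including the empty history and $H$ itself. All other vertices have prize $0$. Apply Theorem~\ref{thm:orient} to the block of the leaf, and let $A_\lambda$ be the visited vertices of positive prize. With these fillings fixed, the left side of \eqref{eq:dual} is $-\nu\theta$ plus a sum over nodes of terms that depend only on the history and the option. Maximize it by dynamic programming on the tree of histories.

Let $P^*$ be a disjoint filled plan attaining $\Phi_q(a,b)$, with sets $A^*_\lambda$. Its underlying plan, with our fillings, makes the left side at least
\[
\nu\Big(\sum_\lambda\big(|A_\lambda^*|+\Psi_{q+1}(a_\lambda,b_\lambda)\big)-\theta\Big)+\sum_{H,v}\beta_{H,v}\Big(\chi_H(P^*)-\frac{N_{H,v}(P^*)}{\alpha}\Big)\ \ge\ \nu\,(\Phi_q(a,b)-\theta).
\]
So if $\theta\le\Phi_q(a,b)$, we always find a violated inequality.

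Run the ellipsoid method~\cite{GLS} with this oracle, and abandon $\theta$ if the oracle ever finds no violation. Otherwise the method ends in polynomial time, and the inequalities it generated have no nonnegative solution. By Farkas' lemma, some distribution on the generated plans satisfies \eqref{eq:lp2} and $\E_\pi[\val]\ge\theta$. We find it by linear programming. Let $\Psi_q(a,b)$ be the largest target that is not abandoned.
\end{proof}

\subsection{Rounding}

Put $\eps=1/(2Q+\lceil\log M\rceil)$, so that $1/\eps=O(\log\log n)$. The following procedure $\textsc{Route}(q,a,b)$ returns an $(a,b)$-walk.

\begin{enumerate}
\item If $q>Q$ or $X_q(a,b)=\emptyset$, return the direct walk.
\item Let $\pi$ be the distribution for $(q,a,b)$. Sample a filled plan from the top down. At a node with history $H$, draw its option from the distribution that $\pi$ gives conditioned on $\chi_H=1$, using fresh randomness. Here a leaf option includes its walk and its set $A_\lambda$.
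\item Independently for each leaf $\lambda$, with probability $\eps$ \emph{use} the leaf: take its walk and \emph{collect} $A_\lambda$. Otherwise take the walk returned by $\textsc{Route}(q+1,a_\lambda,b_\lambda)$.
\item Join $a$, the walks of the leaves in order, and $b$ by direct moves and waiting.
\end{enumerate}

By induction on depth, Step 2 gives each pair of a history and an option the same probability as $\pi$ does. Given the option at an internal node, its two subtrees are sampled independently.

\begin{lemma}\label{lem:round}
Fix a call and a vertex $v$, and disregard what its recursive calls collect. Let $e$ be the expected number of used leaves with $v\in A_\lambda$. Then $e\le\eps$, and the call collects $v$ with probability at least $e/2$.
\end{lemma}
\begin{proof}
Consider a history $H$ of positive probability, and condition on reaching it. Let $e(H)$ be the expected number of used leaves at or below $H$ with $v\in A_\lambda$, and let $\phi(H)$ be the probability that there is at least one. By \eqref{eq:lp2},
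\[
e(H)=\eps\,\E_\pi[N_{H,v}]/\E_\pi[\chi_H]\le\eps .
\]
Let $M(H)$ be the largest number of leaves at or below $H$ where $v$ is admissible, over all plans containing $H$. If $M(H)=0$, then $e(H)=0$. Otherwise we prove from the bottom up that
\[
\phi(H)\ge e(H)/\gamma,\qquad\text{where }\gamma=1+\eps\log M(H).
\]

It suffices to prove this conditioned on each option at $H$. For a leaf option the probability equals the expectation. For a cut with child histories $H_1,H_2$, write $e_i=e(H_i)$ and $\phi_i=\phi(H_i)$. The two subtrees can be chosen independently of each other, so $M(H_1)+M(H_2)\le M(H)$. By symmetry assume $M(H_2)\le M(H)/2$. If $M(H_2)=0$, the claim follows from induction for $H_1$. Otherwise induction gives $\phi_1\ge e_1/\gamma$ and $\phi_2\ge e_2/(\gamma-\eps)$. Since $e_1\le\eps$,
\[
\phi_1+(1-\phi_1)\phi_2\ \ge\ \frac{e_1}\gamma+\Big(1-\frac{e_1}\gamma\Big)\frac{e_2}{\gamma-\eps}\ \ge\ \frac{e_1+e_2}\gamma .
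\]
At the root, Theorem~\ref{thm:overlap} gives $\gamma\le1+\eps\log M\le2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Run $\textsc{Route}(1,a,b)$ on an initial block that maximizes $\Psi_1$. By Theorem~\ref{thm:structure}, $\Psi_1(a,b)\ge\opt/16$. Every collected vertex is safe for the end of its leaf, so it is visited on time.

Let $\psi_q$ be the expected sum of $\Psi_q$ over the calls of stage $q$. Let $L_q$ be the expected sum of $|A_\lambda|$ over all leaves sampled in stage $q$, whether used or not. A call with empty ground set has $\Psi_q=0$, by \eqref{eq:lp1} and induction from the last stage. Hence \eqref{eq:lp1} gives
\[
\psi_q\le\alpha L_q+\frac{\psi_{q+1}}{1-\eps}.
\]
Since $\psi_{Q+1}=0$ and $(1-\eps)^Q\ge1/2$, we get $\sum_qL_q\ge\Psi_1(a,b)/(2\alpha)$.

In each stage, at most one call has a given vertex $v$ in its ground set. Indeed, stage $1$ has one call, and the calls of any later stage have disjoint time spans $[t(a),t(b))$. By Lemma~\ref{lem:round}, stage $q$ therefore collects at least $\eps L_q/2$ distinct vertices in expectation. By the same lemma, conditioned on everything in stages $1,\dots,q$, the later stages collect $v$ with probability at most $\eps Q\le1/2$. Count each vertex in the last stage that collects it. The expected number of distinct collected vertices is then at least
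\[
\frac\eps4\sum_qL_q\ \ge\ \frac{\eps}{128\alpha}\,\opt\ =\ \Omega\Big(\frac{\opt}{\log\log n}\Big).
\]

At most $n$ calls per stage have a nonempty ground set, and each samples a tree with $O(n)$ nodes. Together with Lemma~\ref{lem:lp}, this shows that the running time is polynomial.

It remains to remove the randomness. For each $v$ and each $(q,a,b,H)$ of positive probability, compute the probability that the process starting at that node, including its recursive calls, does not collect $v$. These probabilities satisfy a bottom-up recurrence of sums and products. They have polynomial bit length, since a run makes polynomially many choices and all choice probabilities have a common denominator of polynomial bit length. After any sequence of choices, the unfinished parts of the process are independent. So we can compute the conditional expectation of the number of distinct collected vertices, and make each choice so that it does not decrease.
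\end{proof}

\noindent{\bf Monotone rewards (proof of Corollary~\ref{cor:monotone}):}
If an end vertex $s'$ and a budget $T\ge d(s,s')$ are given, set $w_v(t)=0$ for $t>T-d(v,s')$. Any walk can then go from its last rewarded visit directly to $s'$ within the budget.

With integer distances, it suffices to consider integer visit times up to $n\max d$. Let $w^*=\max_vw_v(d(s,v))$, which is a lower bound on the optimum. We may assume $w^*>0$, and we put $u=w^*/(2n)$. Replace $v$ by $\lfloor w_v(d(s,v))/u\rfloor$ copies at distance zero from each other. The deadline of copy $i$ is the last relevant time at which $w_v\ge iu$, found by binary search.

This is an instance of deadline TSP with at most $2n^2$ copies and a start vertex. The reward of a walk is at least $u$ times the number of copies it serves, and exceeds that amount by at most $nu=w^*/2$. Apply Theorem~\ref{thm:main}, and return the better of its walk and the direct walk that earns $w^*$. The second choice covers the one unit that Theorem~\ref{thm:main} may count for the start vertex. \qed

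\begin{thebibliography}{99}

\bibitem{BLR} E.~Bamas, S.~Li, and L.~Rohwedder. Randomized rounding over dynamic programs. arXiv:2511.03490, 2025.

\bibitem{Bansal} N.~Bansal, A.~Blum, S.~Chawla, and A.~Meyerson. Approximation algorithms for deadline-TSP and vehicle routing with time-windows. In \emph{STOC}, 2004.

\bibitem{BN} A.~Belgi and Z.~Nutov. Group Steiner tree and directed submodular orienteering. arXiv:2612.31745, 2026.

\bibitem{Blum} A.~Blum, S.~Chawla, D.~R. Karger, T.~Lane, A.~Meyerson, and M.~Minkoff. Approximation algorithms for orienteering and discounted-reward TSP. \emph{SIAM J. Comput.}, 37, 2007.

\bibitem{CV} R.~Carr and S.~Vempala. Randomized metarounding. \emph{Random Structures \& Algorithms}, 20, 2002.

\bibitem{CKP} C.~Chekuri, N.~Korula, and M.~P\'al. Improved algorithms for orienteering and related problems. \emph{ACM Trans. Algorithms}, 8, 2012.

\bibitem{CP} C.~Chekuri and M.~P\'al. A recursive greedy algorithm for walks in directed graphs. In \emph{FOCS}, 2005.

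\bibitem{CH} K.~Chen and S.~Har-Peled. The Euclidean orienteering problem revisited. \emph{SIAM J. Comput.}, 38, 2008.

\bibitem{FRT} J.~Fakcharoenphol, S.~Rao, and K.~Talwar. A tight bound on approximating arbitrary metrics by tree metrics. \emph{J. Comput. Syst. Sci.}, 69, 2004.

\bibitem{FL} B.~Farbstein and A.~Levin. Deadline TSP. \emph{Theoret. Comput. Sci.}, 771, 2019.

\bibitem{FS} Z.~Friggstad and C.~Swamy. Constant-factor approximation to deadline TSP and related problems in (almost) quasi-polytime. In \emph{ICALP}, LIPIcs 198, 67:1--67:21, 2021.

\bibitem{GKR} N.~Garg, G.~Konjevod, and R.~Ravi. A polylogarithmic approximation algorithm for the group Steiner tree problem. \emph{J. Algorithms}, 37, 2000.

\bibitem{GLS} M.~Gr\"otschel, L.~Lov\'asz, and A.~Schrijver. \emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.

\bibitem{RS} K.~Ren and M.~R. Salavatipour. Approximation schemes for orienteering and deadline TSP in doubling metrics. In \emph{APPROX/RANDOM}, 2025. arXiv:2405.00818.

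\bibitem{RZ} L.~Rohwedder and R.~Zenklusen. Strong and compact policies for submodular Markov decision processes via LP-based submodular orienteering. arXiv:2609.15539, 2026.

\bibitem{ZX} J.~Zhao and M.~Xiao. Directed $k$-tour, $k$-stroll, and orienteering: constant-factor approximations and the effect of time windows. arXiv:2612.20885, 2026.

\end{thebibliography}

\end{document}
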